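\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.0in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\e}[1]{\emph{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\vphi}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ten}{\otimes}
\newcommand{\h}[1]{\hat{#1}}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

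\title{Uncomputable Capacities Arising from Group Translation Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We apply the dual pair of quantum channels attached to a finite abelian group, random translations and Schur multipliers, to the dimension problem for single-letter capacity formulas. Letting a measurement of a control system choose the translation, we obtain channels whose quantum capacity with symmetric side channels is expressed exactly in terms of the control system. This gives a channel with ten-dimensional input for which no finite-dimensional side channel attains the formula of Smith, Smolin and Winter. Together with $\mathrm{MIP}^*=\mathrm{RE}$, it shows that no algorithm approximates this capacity to within any additive constant. We prove the same inapproximability for the entangling capacity of a bipartite unitary and for the entangling rate of a bipartite Hamiltonian. In particular, none of the three admits a computable bound on the ancilla dimension, even if a constant error is allowed.\end{abstract}

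\maketitle

\section{Introduction}

Let $G$ be a finite abelian group,{\let\thefootnote\relax\footnotetext{2020 \e{Mathematics Subject Classification} Primary: 81P45, 81P47; Secondary: 43A35, 03D35.\\[1ex] \e{Keywords}: translation channels, Schur multipliers; symmetric side channels, entangling capacity, uncomputability.}} and let $r_s$ denote translation by $s$ on $\ell^2(G)$. The unitary $V(\delta_s\ten\delta_t)=\delta_s\ten\delta_{s+t}$ carries a product state $\sigma\ten\rho$ to a state whose second and first marginals are
\begin{equation}\label{pair}\Theta(\mu)(\rho)=\sum_{s\in G}\mu(s)r_s\rho r_s^*\quad\text{and}\quad\h{\Theta}(\vphi)(\sigma)=\big[\vphi(s-t)\sigma_{s,t}\big]_{s,t\in G},\end{equation}
where $\mu(s)=\sigma_{s,s}$ and $\vphi(s)=\tr(\rho r_s)$. Crann and Neufang \cite{CN} studied these two families of channels, for general locally compact groups, through representations of multiplier algebras \cite{NRS}. They exploited the duality between the families, and they turned questions about the Schur maps $\h{\Theta}(\vphi)$, such as the value of the quantum capacity, into questions about a family of Gram vectors.

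Several capacities in quantum information are given by an additive single-letter formula in which an auxiliary system has unrestricted dimension. One is the quantum capacity with symmetric side channels, $Q_{ss}$, introduced by Smith, Smolin and Winter as an additive upper bound on the quantum capacity. They asked whether the dimension of the side channel in their formula can be bounded \cite{SSW}. Two others are the entangling capacity of a bipartite unitary \cite{BHLS,LHL} and the entangling rate of a bipartite Hamiltonian \cite{DVCLP}, for which the question of ancilla size goes back to Bennett, Harrow, Leung and Smolin \cite{BHLS}. The entangling rate has a finite upper bound that does not depend on the ancillas \cite{B,VMV}, but this gives no means of evaluating it. To our knowledge it has remained open whether any of the three quantities is computable.

The closest recent results concern other formulas. Ahmed and Smith \cite{AS} showed that the infimum defining squashed entanglement need not be attained in finite dimensions, and Wolff, Christandl, Durhuus, Hirche and Winter \cite{WCDHW} did the same for the quantum information bottleneck. These results exclude exact optimizers, while leaving room for approximation in a dimension that depends on the error. For multiple access channels whose two senders share entanglement, Leditzky, Alhejji, Levin and Smith \cite{LALS} obtained undecidability by embedding nonlocal games. The quantities considered here involve no second sender.

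In this paper we show that all three are uncomputable, to within any additive constant. The idea is to let the measure $\mu$ in (\ref{pair}) be produced by measuring a control system that the sender prepares in a prescribed subspace. The receiver then sees a translation channel, the environment sees the dual Schur map, and the capacity becomes a property of the linear relations defining the subspace. Section 2 collects the definitions and entropy estimates. In section 3 we attach an invariant $\beta$ to a control space, and show that it need not be attained and that it encodes the halting problem. Section 4 expresses $Q_{ss}$ exactly in terms of $\beta$, and answers the question of \cite{SSW} in the negative with an explicit channel. Gates and Hamiltonians are treated in section 5.

\section{Preliminaries}

All Hilbert spaces are finite-dimensional and logarithms are to base 2. We write $S$ for the von Neumann entropy, $S(X|E)=S(XE)-S(E)$, and $D(\cdot\|\cdot)$ for the relative entropy. We use strong subadditivity, data processing, and weak monotonicity $S(X|E)+S(X|F)\geq0$, which is an equality for pure states on $XEF$; see \cite{T}. The binary entropy satisfies $h_2(p)\leq2\sqrt{p(1-p)}$.

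If $X$ is classical and $p$ is the least probability of error in guessing $X$ by measuring $E$, then
\begin{equation}\label{guess}p\leq S(X|E)\leq h_2(p)+p\log\abs{X}.\end{equation}
The first inequality holds because $-\log(1-p)$ is the conditional min-entropy \cite{KRS1}, which is at most $S(X|E)$. The second is Fano's inequality. For arbitrary states with $\frac12\norm{\rho-\sigma}_1\leq\ep\leq1$, Winter's continuity bound \cite[Lemma 2]{W} implies
\begin{equation}\label{AFW}\abs{S(X|E)_\rho-S(X|E)_\sigma}\leq2\ep\log\dim X+2\sqrt{\ep}.\end{equation}

Let $\Phi$ be a channel in the Schr\"odinger picture, with Stinespring isometry $A\rightarrow B\ten C$. Its maximal coherent information is $Q^{(1)}(\Phi)=\max(S(B)-S(C))$, the maximum being taken over input states. Let $\mc{A}_d$ be the channel whose Stinespring isometry is the inclusion $\mathrm{Sym}^2(\C^d)\subseteq\C^d\ten\C^d$. It is shown in \cite{SSW} that the \e{quantum capacity with symmetric side channels} is
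\begin{equation}\label{Qss}Q_{ss}(\Phi)=\sup_dQ^{(1)}(\Phi\ten\mc{A}_d).\end{equation}
For a state $\om$ on $A\ten E\ten F$ we put
\begin{equation*}\Delta(\Phi,\om)=\tfrac12\big(S(BE)-S(CE)+S(BF)-S(CF)\big).\end{equation*}
The following reformulation is essentially in \cite{SSW}.

\begin{prop}\label{sym} For every $d$ there is a state $\om$ with $Q^{(1)}(\Phi\ten\mc{A}_d)=\Delta(\Phi,\om)$. Moreover, $Q_{ss}(\Phi)=\sup\Delta(\Phi,\om)$, over all $E$, $F$ and $\om$.\end{prop}
\begin{proof} Regard an input to $\Phi\ten\mc{A}_d$ as a state on $A\ten E\ten F$ with $E=F=\C^d$. Its coherent information is $S(BE)-S(CF)$, which by symmetry equals $S(BF)-S(CE)$, and hence $\Delta(\Phi,\om)$. Conversely, given any $\om$, embed $E\ten F$ into $\mathrm{Sym}^2(E\oplus F)$ by $\xi\ten\eta\mapsto(\xi\ten\eta+\eta\ten\xi)/\sqrt2$. The output is then $\frac12\om_{BE}\oplus\frac12\om_{BF}$ and the environment is $\frac12\om_{CE}\oplus\frac12\om_{CF}$, so the coherent information is $\Delta(\Phi,\om)$.\end{proof}

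For a vector $\phi\in H_1\ten H_2$, not necessarily normalized, with reduced operators $\phi_1$ and $\phi_2$, let
\begin{equation*}\mc{E}(\phi)=-\tr(\phi_1\log\phi_1)\quad\text{and}\quad\kappa(\phi)=-(\log\phi_1\ten1)\phi=-(1\ten\log\phi_2)\phi.\end{equation*}
Viewing $\phi$ as a matrix, put $\tilde\phi=\left(\begin{smallmatrix}0&\phi\\ \phi^*&0\end{smallmatrix}\right)$. Then $\tr(\tilde\phi\tilde\zeta)=2\re\la\phi,\zeta\ra$, $\widetilde{\kappa(\phi)}=-\tilde\phi\log\tilde\phi^2$, and $\mc{E}(\phi)=-\frac12\tr(\tilde\phi^2\log\tilde\phi^2)$. Since $x^2\log x^2$ is continuously differentiable, so is $\mc{E}$, and its derivative at $\phi$ is
\begin{equation}\label{der}\zeta\mapsto2\re\la\kappa(\phi)-(\log e)\phi,\zeta\ra.\end{equation}
The \e{entangling capacity} of a unitary $U$ on $A\ten B$ and the \e{entangling rate} of a Hamiltonian $h$ on $A\ten B$ are
\begin{equation}\label{ent}\Ent(U)=\sup_\Psi\big(\mc{E}(U\Psi)-\mc{E}(\Psi)\big),\qquad\Gamma(h)=\sup_\Psi\frac{d}{dt}\Big|_{t=0}\mc{E}(e^{-ith}\Psi).\end{equation}
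Here $\Psi$ ranges over unit vectors in $(A\ten E)\ten(B\ten F)$, with arbitrary ancillas $E$ and $F$. By \cite{BHLS}, these are the asymptotic rates at which $U$ and $h$ generate entanglement. By (\ref{der}), the derivative in (\ref{ent}) equals $2\re\la\kappa(\Psi),-ih\Psi\ra$.

Channels, unitaries and Hamiltonians are presented to an algorithm by matrices with algebraic entries. We call one of the functions $Q_{ss}$, $\Ent$, $\Gamma$ \e{inapproximable} if there is no constant $c$ for which some algorithm outputs, on every input, a rational number within $c$ of its value.

\begin{prop}\label{conseq} Suppose that one of these functions is inapproximable.
\begin{enumerate}
\item For no constant $c$ can one compute, from the input, an ancilla dimension at which the supremum in (\ref{Qss}) or (\ref{ent}) is reached to within $c$.
\item No algorithm produces, on every input, a sequence of upper bounds converging to the value.
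\end{enumerate}\end{prop}
\begin{proof} With the ancilla dimension fixed, each quantity is the maximum of a computable continuous function on a sphere or a state space, and so it is computable to any accuracy. This gives (1). It also gives a computable sequence of lower bounds converging to the value, and (2) follows.\end{proof}

\section{Control Spaces}

\begin{defn} A \e{control space} is a nonzero subspace $R\subseteq\ell^2(J\times G)$, where $J$ is a finite set and $G$ is a finite abelian group. Given a state $\om$ on $R\ten E\ten F$, measure $R$ in the standard basis of $\ell^2(J\times G)$, and record the outcome $(j,s)$ in classical registers $J$ and $X$. We set
\begin{equation*}b(\om)=S(X|JE)+S(X|JF)\quad\text{and}\quad\beta(R)=\inf_{E,F,\om}b(\om).\end{equation*}\end{defn}

Thus two parties, holding $E$ and $F$, are told $j$, and $b(\om)$ is their total uncertainty about $s$. Clearly $0\leq\beta(R)\leq2\log\abs{G}$. Adjoining a purifying system to $E$ does not increase $b$, so pure states suffice. A vector in $R\ten E\ten F$ is the same thing as a family $\psi=(\psi_{j,s})$ of vectors in $E\ten F$ that satisfies the linear relations defining $R$. By (\ref{guess}), $b(\psi)=0$ precisely when, for each $j$, the vectors $\psi_{j,s}$ have mutually orthogonal supports both on $E$ and on $F$. This is a form of the orthogonality broadcasting studied in \cite{GAVC}, with the difference that we prescribe only linear relations between the states.

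\begin{prop}\label{add} Let $R_1$ and $R_2$ be control spaces, and regard $R_1\ten R_2$ as a control space over $J_1\times J_2$ and $G_1\times G_2$. Then $\beta(R_1\ten R_2)=\beta(R_1)+\beta(R_2)$.\end{prop}
\begin{proof} Product states give one inequality. For the other, write
\begin{equation*}S(X_1X_2|J_1J_2E)=S(X_1|J_1J_2E)+S(X_2|J_2J_1X_1E),\end{equation*}
and likewise for $F$. Conditioning on a value of $J_2$ leaves a state on $R_1\ten E\ten F$, so the two first terms add up to at least $\beta(R_1)$. Conditioning on a value of $J_1X_1$ leaves a state on $R_2\ten E\ten F$, so the two second terms add up to at least $\beta(R_2)$.\end{proof}

Our first example adapts the use of five projections in \cite{DPP,MR}. It relies on a theorem of Kruglyak, Rabanovich and Samo\u{\i}lenko \cite{KRS2}: for each rational $\alpha\in[\frac{5-\sqrt5}{2},\frac{5+\sqrt5}{2}]$, some matrix algebra contains five projections with sum $\alpha1$.

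\begin{example}\label{five} Let $J=\{1,\dots,5\}$ and $G=\Z_2$. Let $R_5$ consist of those $f\in\ell^2(J\times G)$ for which there is a scalar $c$ with
\begin{equation*}f(j,0)+f(j,1)=c\quad(j\in J),\qquad\sum_{j\in J}f(j,1)=\sqrt5\,c.\end{equation*}
This is a five-dimensional control space.\end{example}

\begin{prop}\label{notatt} We have $\beta(R_5)=0$, but $b(\om)>0$ for every state $\om$.\end{prop}
\begin{proof} Take a rational $\alpha$ close to $\sqrt5$ and projections $p_j\in M_n(\C)$ with $\sum_jp_j=\alpha1$. Let $\Omega\in\C^n\ten\C^n$ be the standard maximally entangled unit vector, and put
\begin{equation*}\psi_{j,1}=(p_j\ten1)\Omega+\tfrac15(\sqrt5-\alpha)\Omega,\qquad\psi_{j,0}=\Omega-\psi_{j,1}.\end{equation*}
Then $\psi\in R_5\ten\C^n\ten\C^n$ and $\norm{\psi}^2\geq5/2$. Measuring $p_j$ on $E$, or its transpose on $F$, guesses $s$ with error probability $O((\sqrt5-\alpha)^2)$. Hence $\beta(R_5)=0$ by (\ref{guess}).

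Suppose that $b$ vanishes at some state, and hence at some unit vector $\psi$. The common sum $\xi=\psi_{j,0}+\psi_{j,1}$ is nonzero, because the two summands are orthogonal for each $j$. If $P_j$ and $P_j'$ are the support projections of $\psi_{j,1}$ on $E$ and on $F$, then
\begin{equation*}(P_j\ten1)\xi=\psi_{j,1}=(1\ten P_j')\xi.\end{equation*}
It follows that $P_j$ leaves invariant the support $E_0$ of $\xi$ on $E$, and so restricts to a projection on $E_0$. The last relation defining $R_5$ gives $\sum_jP_j=\sqrt5\,1$ on $E_0$. Taking traces shows that $\sqrt5\dim E_0$ is an integer, which is absurd.\end{proof}

\begin{remark} The identity $(P\ten1)\xi=(1\ten P')\xi$ is the usual route from synchronous correlations to traces \cite{PSSTW}. When it holds, the Gram matrix of the normalized vectors $\psi_{j,0}-\psi_{j,1}$ has the form $\tau(u_k^*u_j)$, for unitaries $u_j$ and a tracial state $\tau$. This is the condition of Haagerup and Musat \cite{HM} for a Schur map to be factorizable, whose failure gives the counter-examples to the asymptotic Birkhoff conjecture in \cite{CN}.\end{remark}

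\subsection{The Halting Problem}

We need an approximate form of the argument above. Operators on $E$ or $F$ will act on $E\ten F$ without further notation.

\begin{lem}\label{povm} Let $\psi\in R\ten E\ten F$ be a unit vector with $b(\psi)\leq\ep$, and put $\psi_j=\sum_s\psi_{j,s}$. For each $j$ there are POVMs $(P_{j,s})_s$ on $E$ and $(P'_{j,s})_s$ on $F$ such that
\begin{equation*}\norm{P_{j,s}\psi_j-\psi_{j,s}}\leq\sqrt{\abs{G}\ep}\quad\text{and}\quad\norm{P'_{j,s}\psi_j-\psi_{j,s}}\leq\sqrt{\abs{G}\ep}.\end{equation*}
Moreover, $\abs{\la\psi_{j,s},\psi_{j,t}\ra}\leq2\sqrt\ep$ whenever $s\neq t$.\end{lem}
\begin{proof} By (\ref{guess}) there are POVMs on $E$ for which the numbers $\ep_{j,s}=\la(1-P_{j,s})\psi_{j,s},\psi_{j,s}\ra$ sum to at most $\ep$. We have $\norm{(1-P_{j,s})\psi_{j,s}}^2\leq\ep_{j,s}$. For $t\neq s$ we have $P_{j,s}^2\leq1-P_{j,t}$, so $\norm{P_{j,s}\psi_{j,t}}^2\leq\ep_{j,t}$. Therefore
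\begin{equation*}\norm{P_{j,s}\psi_j-\psi_{j,s}}\leq\sum_{t\in G}\sqrt{\ep_{j,t}}\leq\sqrt{\abs{G}\ep}.\end{equation*}
The argument for $F$ is the same. The last claim follows on writing $\la\psi_{j,s},\psi_{j,t}\ra$ as the sum of $\la(1-P_{j,s})\psi_{j,s},\psi_{j,t}\ra$ and $\la\psi_{j,s},P_{j,s}\psi_{j,t}\ra$.\end{proof}

A \e{nonlocal game} consists of a finite set $I$ of questions, a set of answers which we identify with $\Z_m$ for some $m\geq2$, a probability distribution $\nu$ on $I\times I$, and a set $L$ of losing quadruples $(u,s,v,t)$ with $\nu(u,v)>0$. A \e{strategy} consists of a unit vector $\xi\in E\ten F$ and POVMs $(P_{u,s})_s$ on $E$ and $(P'_{v,t})_t$ on $F$. It loses with probability
\begin{equation*}\sum_{(u,s,v,t)\in L}\nu(u,v)\la P_{u,s}\xi,P'_{v,t}\xi\ra.\end{equation*}
We use the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen in the following form. Part (1) is their perfect projective and consistent strategy, restricted to the support of its state.

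\begin{thm}\cite{JNVWY}\label{MIP} There is an algorithm that assigns a nonlocal game to each Turing machine $\mathsf{M}$, with the following properties.
\begin{enumerate}
\item If $\mathsf{M}$ halts, then for some $n$ there are projections $p_{u,s}\in M_n(\C)$ with $\sum_sp_{u,s}=1$ for all $u\in I$, and $p_{u,s}p_{v,t}=0$ for all $(u,s,v,t)\in L$.
\item If $\mathsf{M}$ does not halt, then every strategy loses with probability at least $1/2$.
\end{enumerate}\end{thm}

\begin{thm}\label{core} There is an algorithm that, given a Turing machine $\mathsf{M}$ and $k\in\N$, produces a rational basis of a control space $R$ such that $\beta(R)=0$ if $\mathsf{M}$ halts, and $\beta(R)\geq k$ if it does not.\end{thm}
\begin{proof} Take the game of Theorem \ref{MIP}. Let $G=\Z_m$, $J=I\sqcup L$ and $N=\abs{J}\abs{G}$. Let $R_0$ be the space of all $f\in\ell^2(J\times G)$ such that
\begin{itemize}
\item the sum $\sum_sf(u,s)$ does not depend on $u\in I$;
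\item for $j=(u,s,v,t)\in L$ we have $f(j,0)=f(u,s)$ and $f(j,1)=f(v,t)$, and $f(j,\cdot)$ vanishes at the other elements of $G$.
\end{itemize}

Suppose that $\mathsf{M}$ halts. The vectors $\psi_{u,s}=(p_{u,s}\ten1)\Omega$ determine a nonzero element $\psi$ of $R_0\ten\C^n\ten\C^n$. The supports of $\psi_{u,s}$ are $p_{u,s}$ and its transpose. For each $j\in J$ the relevant supports are therefore orthogonal on both sides, and $\beta(R_0)=0$.

Suppose that $\mathsf{M}$ does not halt. Assume that a unit vector $\psi$ has $b(\psi)=\ep<(1600N^5)^{-1}$, so that $\eta:=\sqrt{\abs{G}\ep}<(40N^2)^{-1}$. Let $\xi=\sum_s\psi_{u,s}$, which does not depend on $u$, and take POVMs as in Lemma \ref{povm}. Each of the $N$ coordinates of $\psi$ is zero or is one of the $\psi_{u,s}$, so it has norm at most $\norm{\xi}+\eta$. Hence $1\leq\sqrt N(\norm{\xi}+\eta)$, and $\norm{\xi}^2\geq(4N)^{-1}$. For $j=(u,s,v,t)\in L$, the lemma gives
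\begin{equation*}\la P_{u,s}\xi,P'_{v,t}\xi\ra\leq\abs{\la\psi_{j,0},\psi_{j,1}\ra}+2\eta+\eta^2\leq5\eta.\end{equation*}
The strategy with state $\xi/\norm{\xi}$ thus loses with probability at most $5\eta\abs{L}\cdot4N\leq20N^2\eta<1/2$, a contradiction. So $\beta(R_0)\geq(1600N^5)^{-1}$.

By Proposition \ref{add}, the tensor power of $R_0$ with exponent $1600N^5k$ has the required properties.\end{proof}

\section{Controlled Translation Channels}

Fix a control space $R\subseteq\ell^2(J\times G)$, and let $K=\ell^2(G)$ be a message register. We define a channel $\Phi_R$ with input $R\ten K$ as follows. It measures $R$, obtaining $(j,s)$, and with probability $1/3$ it translates the message by $s$. The receiver gets the message, the label $j$, and a bit saying whether the translation took place, but does not get $s$. On product inputs,
\begin{equation*}\Phi_R(\sigma\ten\rho)=\bigoplus_{j\in J}\Big(\tfrac23\mu_j(G)\rho\ \oplus\ \tfrac13\Theta(\mu_j)(\rho)\Big),\qquad\mu_j(s)=\la\sigma\delta_{j,s},\delta_{j,s}\ra.\end{equation*}
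Measuring one input in order to choose the noise on another is a device familiar from retrocorrectable and rocket channels \cite{BDSS,SS}. The branch without translation serves to penalize a sender who correlates the message with the control in order to undo the translation in advance. The weights are chosen so that this gain and this penalty cancel exactly in the estimate below.

\begin{thm}\label{formula} Let $R$ be a control space. Every state $\om$ on $R\ten K\ten E\ten F$ satisfies
\begin{equation}\label{upper}\Delta(\Phi_R,\om)\leq\log\abs{G}-\tfrac16b(\om_{REF}),\end{equation}
with equality when $\om$ is the product of a pure state on $R\ten E\ten F$ and the maximally mixed state on $K$. Consequently,
\begin{equation*}Q_{ss}(\Phi_R)=\log\abs{G}-\tfrac16\beta(R).\end{equation*}\end{thm}
\begin{proof} Write $\ell^2(J\times G)=\ell^2(J)\ten X$, where in this proof $X=\ell^2(G)$ is a quantum register. A Stinespring isometry for $\Phi_R$ copies $j$ and the random bit to both the receiver and the environment, applies $V$ to $X\ten K$ if the bit is set, and sends $K$ to the receiver and $X$ to the environment. Let $p_j$ be the probability of $j$, and let $\om^j$ be the conditional state on $XKEF$. For a state $\sigma$ on these registers, put
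\begin{equation*}F(\sigma)=S(K|E)_\sigma+S(K|F)_\sigma-S(X|E)_\sigma-S(X|F)_\sigma.\end{equation*}
The entropies of the classical labels cancel, so
\begin{equation}\label{split}2\Delta(\Phi_R,\om)=\sum_{j\in J}p_j\Big(\tfrac23F(\om^j)+\tfrac13F(V\om^jV^*)\Big).\end{equation}

Fix $j$, and write $\sigma=\om^j$, $\sigma'=V\sigma V^*$ and $\ell=\log\abs{G}$. Let $\pi$ be the maximally mixed state on $K$, and put
\begin{equation*}a_E=\ell-S(K|XE)_\sigma=D(\sigma_{XKE}\|\sigma_{XE}\ten\pi).\end{equation*}
Define $a_F$ in the same way. Weak monotonicity gives $-S(X|E)\leq S(X|KF)$, so in the state $\sigma$,
\begin{equation*}F(\sigma)\leq\ell+S(K|F)+S(X|KF)-S(X|F)=\ell+S(K|XF)=2\ell-a_F.\end{equation*}
Exchanging $E$ and $F$ and averaging, we obtain
\begin{equation}\label{zero}F(\sigma)\leq2\ell-\tfrac12(a_E+a_F).\end{equation}

For the other branch we use the duality (\ref{pair}). The positive definite function of $\pi$ is $\delta_0$, and $\h{\Theta}(\delta_0)$ is the conditional expectation onto the diagonal matrices. Let $\bar\sigma$ be the result of applying $\h{\Theta}(\delta_0)$ to the register $X$ of $\sigma$. Applying $V$ and discarding $K$ sends $\sigma_{XKE}$ to $\sigma'_{XE}$, and it sends $\sigma_{XE}\ten\pi$ to $\bar\sigma_{XE}$. Since $V$ is diagonal on $X$, the state $\bar\sigma_{XE}$ is also the block diagonal part of $\sigma'_{XE}$, and the two have the same marginal on $E$. By data processing,
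\begin{equation*}a_E\geq D(\sigma'_{XE}\|\bar\sigma_{XE})=S(\bar\sigma_{XE})-S(\sigma'_{XE})=S(X|E)_{\bar\sigma}-S(X|E)_{\sigma'}.\end{equation*}
The same holds for $F$. As $S(K|E)$ and $S(K|F)$ never exceed $\ell$, it follows that
\begin{equation}\label{one}F(\sigma')\leq2\ell-S(X|E)_{\bar\sigma}-S(X|F)_{\bar\sigma}+a_E+a_F.\end{equation}

When (\ref{zero}) and (\ref{one}) are inserted in (\ref{split}), the terms $a_E$ and $a_F$ cancel. The average over $j$ of $S(X|E)_{\bar\sigma}+S(X|F)_{\bar\sigma}$ is $b(\om_{REF})$, and (\ref{upper}) follows.

Now let $\om$ be the product of a pure state and $\pi$. Then $\sigma_{XEF}$ is pure, so $F(\sigma)=2\ell$. Furthermore, $\sigma'_{KE}=\pi\ten\sigma_E$ and $\sigma'_{XE}=\bar\sigma_{XE}$, and likewise for $F$. So (\ref{one}) is an equality with $a_E=a_F=0$, and therefore (\ref{upper}) is an equality. The formula for $Q_{ss}$ follows from Proposition \ref{sym}.\end{proof}

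\subsection{The Dimension Problem}

Combining Theorem \ref{formula} with the two constructions of section 3 answers the question of Smith, Smolin and Winter, both in its exact and in its approximate form.

\begin{cor}\label{ten} The channel $\Phi=\Phi_{R_5}$ has input dimension $10$ and output dimension $20$. It satisfies $Q_{ss}(\Phi)=1$, while $Q^{(1)}(\Phi\ten\mc{A}_d)<1$ for every $d\in\N$.\end{cor}
\begin{proof} Apply Proposition \ref{notatt}, Theorem \ref{formula} and the first assertion of Proposition \ref{sym}.\end{proof}

\begin{cor}\label{Qssun} The quantum capacity with symmetric side channels is inapproximable.\end{cor}
\begin{proof} From a rational basis of $R$, the Gram--Schmidt process yields Kraus operators for $\Phi_R$ with algebraic entries. An approximation of $Q_{ss}(\Phi_R)$ to within $c$ gives $\beta(R)$ to within $6c$. By Theorem \ref{core} with $k>12c$, this would decide the halting problem.\end{proof}

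By Proposition \ref{conseq}, the size of side channel that brings (\ref{Qss}) within one qubit of its value is not bounded by any computable function of the dimensions of the channel. Likewise, no effective hierarchy of semidefinite programs converges to $Q_{ss}$ from above.

\section{Gates and Hamiltonians}

The invariant $\beta$ also measures the entanglement lost when one of two parties gives up a copy of $s$. Fix a control space $R$, let $H=\ell^2(\{0,1\}\times J\times G)$, and put $d=\dim H$. Define isometries $V_0,V_1:R\rightarrow H\ten H$ as the restrictions of the maps
\begin{align*}V_0\delta_{j,s}&=\tfrac{1}{\sqrt2}\big(\delta_{0,j,s}\ten\delta_{0,j,s}+\delta_{1,j,s}\ten\delta_{1,j,s}\big),\\
V_1\delta_{j,s}&=\tfrac{1}{\sqrt2}\big(\delta_{0,j,0}\ten\delta_{0,j,s}+\delta_{1,j,s}\ten\delta_{1,j,0}\big).\end{align*}
The first party holds the first copy of $H$ and the ancilla $E$, and the second party holds the second copy and $F$.

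\begin{prop}\label{loss} For every unit vector $\psi\in R\ten E\ten F$ we have $\mc{E}(V_1\psi)-\mc{E}(V_0\psi)=-\frac12b(\psi)$.\end{prop}
\begin{proof} We evaluate entropies in the measured state that defines $b(\psi)$. The summands labelled $0$ and $1$ have orthogonal supports on both sides. Computing from either side gives $\mc{E}(V_0\psi)=1+S(JXE)=1+S(JXF)$. For $V_1\psi$, we compute the first summand from the first side and the second summand from the second side, and find $\mc{E}(V_1\psi)=1+\frac12S(JE)+\frac12S(JF)$.\end{proof}

We have $V_1=WV_0$, where $W$ is the unitary that acts by
\begin{equation*}\delta_{0,j,s}\ten\delta_{0,j,t}\mapsto\delta_{0,j,s-t}\ten\delta_{0,j,t},\qquad\delta_{1,j,s}\ten\delta_{1,j,t}\mapsto\delta_{1,j,s}\ten\delta_{1,j,t-s},\end{equation*}
and fixes all other basis vectors. The parties are free to apply $W$ outside the range of $V_0$, so we reward them for staying in it. Let $\Pi=V_0V_0^*$. Give each party $n$ further qubits, let $\Sigma$ exchange these two registers, and set
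\begin{equation*}U_n=W\Pi\ten\Sigma+W(1-\Pi)\ten1.\end{equation*}
Gates conditioned on a nonlocal projection were used by Harrow and Leung \cite{HL} to separate capacities.

\begin{thm}\label{gate} Let $R$ be a control space, and put $M=7\log d+6$. Then
\begin{equation*}0\leq\Ent(U_n)-\big(2n-\tfrac12\beta(R)\big)\leq\Big(\frac{M^4}{2n}\Big)^{1/3}.\end{equation*}\end{thm}
\begin{proof} For the lower bound, use $V_0\psi$ on $H\ten H$, and let each party's $n$ qubits be maximally entangled with a further local ancilla. The exchange adds $2n$ to the entanglement, and Proposition \ref{loss} accounts for the rest.

For the upper bound we count each party's $n$ qubits as part of $E$ or $F$. Let $\phi_0,\phi_1$ be unit vectors whose reduced states on $H\ten H$ have orthogonal supports. Let $\phi=\sqrt{1-p}\,\phi_0+\sqrt p\,\phi_1$ and $x=p^{1/4}$. On $H\ten E$, the reduced state of $\phi$ is within trace distance $\sqrt p$ of the mixture of the reduced states of $\phi_0$ and $\phi_1$, and the two have the same marginal on $E$. By (\ref{AFW}), their entropies differ by at most $g=2x\log d+2x$. The entropy of the mixture exceeds the average entropy by an amount between $0$ and $h_2(p)\leq2x$. Thus
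\begin{equation}\label{super}-g\leq\mc{E}(\phi)-(1-p)\mc{E}(\phi_0)-p\,\mc{E}(\phi_1)\leq g+2x.\end{equation}

Write an arbitrary input as $\Psi=\sqrt{1-p}\,\Psi_0+\sqrt p\,\Psi_1$, with $\Psi_0$ in the range and $\Psi_1$ in the kernel of $\Pi$. Then $U_n\Psi=\sqrt{1-p}\,\Sigma W\Psi_0+\sqrt p\,W\Psi_1$, and (\ref{super}) applies to both decompositions. Exchanging $n$ qubits changes $\mc{E}$ by at most $2n$, and a unitary on $H\ten H$ changes it by at most $2\log d$. With Proposition \ref{loss}, this gives
\begin{equation*}\mc{E}(\Sigma W\Psi_0)-\mc{E}(\Psi_0)\leq2n-\tfrac12\beta(R),\qquad\mc{E}(W\Psi_1)-\mc{E}(\Psi_1)\leq2\log d.\end{equation*}
Since $\frac12\beta(R)\leq\log d$ and $p=x^4\leq x$, we conclude that
\begin{align*}\mc{E}(U_n\Psi)-\mc{E}(\Psi)&\leq(1-p)\big(2n-\tfrac12\beta(R)\big)+2p\log d+2g+2x\\
&\leq2n-\tfrac12\beta(R)+Mx-2nx^4.\end{align*}
The quantity $Mx-2nx^4$ is positive only when $x<(M/2n)^{1/3}$, and the result follows.\end{proof}

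\subsection{Entangling Rates}

For Hamiltonians we need Lipschitz estimates that do not depend on the ancillas. The next lemma is in the spirit of the small incremental mixing bounds of \cite{B,VMV}, and its second part is a standard type of bound on the conditional entropy variance. We write $\mc{E}_E$ and $\kappa_E$ for the functions $\mc{E}$ and $\kappa$ of the cut that separates $E$ from all other registers.

\begin{lem}\label{lip} \e{(1)} Let $\phi$ and $\phi'=\zeta+\zeta'$ be bipartite vectors, where $\zeta$ and $\zeta'$ have orthogonal supports on both sides and $\zeta'$ may be zero. Then
\begin{equation*}\abs{\re\la\kappa(\phi),\zeta\ra-\re\la\phi,\kappa(\zeta)\ra}\leq(\log e)\norm{\phi-\phi'}\norm{\phi+\phi'}.\end{equation*}
\e{(2)} If $\phi\in(H\ten E)\ten F'$, then $\norm{\kappa(\phi)-\kappa_E(\phi)}\leq3\sqrt d\,\norm{\phi}$.\end{lem}
\begin{proof} (1) Take orthonormal eigenbases $(e_k)$ of $\tilde\phi$ and $(e_l')$ of $\tilde\phi'$, with eigenvalues $x_k$ and $y_l$. As $\tilde\zeta\tilde\zeta'=0$, we may assume that $\tilde\zeta e_l'=y_le_l'$ for $l$ in some set $\Lambda$, and that $\tilde\zeta e_l'=0$ otherwise. With $c_{kl}=\abs{\la e_k,e_l'\ra}^2$, twice the difference to be estimated is
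\begin{equation*}\sum_k\sum_{l\in\Lambda}x_ky_l(\log y_l^2-\log x_k^2)c_{kl},\end{equation*}
where terms with $x_ky_l=0$ vanish. The geometric mean is at most the logarithmic mean, so $\abs{xy\ln(y^2/x^2)}\leq\abs{x-y}\abs{x+y}$. By the Cauchy--Schwarz inequality, the sum has modulus at most
\begin{equation*}(\log e)\norm{\tilde\phi-\tilde\phi'}_2\norm{\tilde\phi+\tilde\phi'}_2=2(\log e)\norm{\phi-\phi'}\norm{\phi+\phi'}.\end{equation*}

(2) We may assume that $\phi_E$ and $\phi_{F'}$ are invertible. Let $Z=\phi_E^{-1}\ten\phi_{F'}$, so that $\kappa(\phi)-\kappa_E(\phi)=-(\log Z)\phi$. The inequality $\phi_{HE}\leq d\,(1\ten\phi_E)$ gives
\begin{equation*}\la Z\phi,\phi\ra=\tr\big(\phi_{HE}^2(1\ten\phi_E^{-1})\big)\leq d\norm{\phi}^2.\end{equation*}
Exchanging $E$ and $F'$ gives the same bound for $Z^{-1}$. Since $(\ln z)^2\leq z+z^{-1}$, we obtain $\norm{(\log Z)\phi}\leq(\log e)\sqrt{2d}\,\norm{\phi}$.\end{proof}

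Give each party the space $H\oplus(H\ten\C^{2^n})$. Let $T_0$ be $V_0$, regarded as a map into the product of the first summands. Let $T_1\xi=V_1\xi\ten\Omega$, in the product of the second summands, where $\Omega$ is maximally entangled in $\C^{2^n}\ten\C^{2^n}$. The ranges of $T_0$ and $T_1$ have orthogonal supports on both sides, and
\begin{equation*}h_n=i(T_1T_0^*-T_0T_1^*)\end{equation*}
is a Hamiltonian of norm one.

\begin{thm}\label{ham} There is an absolute constant $c_0$ such that every control space $R$ satisfies
\begin{equation*}0\leq\Gamma(h_n)-\big(n-\tfrac12\beta(R)\big)\leq\frac{c_0d}{n}.\end{equation*}\end{thm}
\begin{proof} For $\xi\in R\ten E\ten F$ and $k=0,1$, Lemma \ref{lip}(2) applied to $V_k\xi$ lets us write
\begin{equation}\label{expand}\kappa(T_k\xi)=T_k\kappa_E(\xi)+kn\,T_k\xi+w_k(\xi),\qquad\norm{w_k(\xi)}\leq3\sqrt d\,\norm{\xi},\end{equation}
where $w_k(\xi)$ lies in the same product of summands as $T_k\xi$. Put
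\begin{equation*}u_k(\xi)=\la w_k(\xi),T_k\xi\ra=\mc{E}(V_k\xi)-\mc{E}_E(\xi).\end{equation*}
By (\ref{der}), the derivative of $u_0$ at $\xi$ is $\zeta\mapsto2\re\la w_0(\xi),T_0\zeta\ra$, so $u_0$ is $6\sqrt d$-Lipschitz on the unit ball. Both functions $u_k$ are homogeneous of degree two, so for $\xi\neq0$ Proposition \ref{loss} gives
\begin{equation}\label{diff}u_1(\xi)-u_0(\xi)=-\tfrac12\norm{\xi}^2\,b(\xi/\norm{\xi}).\end{equation}

Let $\Psi$ be a unit vector, and put $\psi=T_0^*\Psi$ and $\chi=T_1^*\Psi$. The rate at $\Psi$ is
\begin{equation*}\gamma=2\re\la\kappa(\Psi),T_1\psi-T_0\chi\ra.\end{equation*}
If $\Psi=T_0\psi+T_1\psi$, then $\norm{\psi}^2=\frac12$ and $\kappa(\Psi)=\kappa(T_0\psi)+\kappa(T_1\psi)$. In this case (\ref{expand}) and (\ref{diff}) give $\gamma=n-\frac12b(\sqrt2\psi)$, which proves the lower bound.

In general, define $\ep\geq0$ by $\ep^2=1-2\re\la\psi,\chi\ra$. Decomposing $\Psi$ along the ranges of $T_0$ and $T_1$ and their complement shows that
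\begin{equation}\label{close}\norm{\Psi-(T_0+T_1)\psi}=\norm{\Psi-(T_0+T_1)\chi}=\ep,\qquad\norm{\psi-\chi}\leq\ep.\end{equation}
All implied constants below are absolute. We apply Lemma \ref{lip}(1) with $\phi=\Psi$ twice, first with $(\zeta,\zeta')=(T_1\psi,T_0\psi)$ and then with $(\zeta,\zeta')=(T_0\chi,T_1\chi)$. Using (\ref{expand}), we get
\begin{align*}\tfrac12\gamma&=\re\la\Psi,\kappa(T_1\psi)\ra-\re\la\Psi,\kappa(T_0\chi)\ra+O(\ep)\\
&=n\,\re\la\chi,\psi\ra+\big(\re\la\chi,\kappa_E(\psi)\ra-\re\la\psi,\kappa_E(\chi)\ra\big)+\re\la\Psi,w_1(\psi)\ra-\re\la\Psi,w_0(\chi)\ra+O(\ep).\end{align*}
The term in parentheses is $O(\ep)$, by Lemma \ref{lip}(1) for the cut that separates $E$. By (\ref{close}) and the Lipschitz bound on $u_0$,
\begin{equation*}\re\la\Psi,w_1(\psi)\ra=u_1(\psi)+O(\sqrt d\,\ep),\qquad\re\la\Psi,w_0(\chi)\ra=u_0(\chi)+O(\sqrt d\,\ep)=u_0(\psi)+O(\sqrt d\,\ep).\end{equation*}
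Hence (\ref{diff}) gives $\gamma\leq n(1-\ep^2)-\norm{\psi}^2\beta(R)+O(\sqrt d\,\ep)$. By (\ref{close}) we have $\sqrt2\norm{\psi}\geq1-\ep$, so $\norm{\psi}^2\geq\frac12-\ep$. Also $\beta(R)\leq2\log d=O(\sqrt d)$. Thus, for an absolute constant $c$,
\begin{equation*}\gamma\leq n-\tfrac12\beta(R)+c\sqrt d\,\ep-n\ep^2\leq n-\tfrac12\beta(R)+\frac{c^2d}{4n}.\qedhere\end{equation*}\end{proof}

\begin{cor}\label{entun} The entangling capacity of bipartite unitaries is inapproximable, even for unitaries with rational entries. The entangling rate of bipartite Hamiltonians is inapproximable, even for Hamiltonians of norm one.\end{cor}
\begin{proof} From a rational basis of $R$ one computes the rational matrices $U_n$ and the algebraic matrices $h_n$. One can also compute an $n$ for which the error terms in Theorems \ref{gate} and \ref{ham} are at most $1$. An approximation of $\Ent(U_n)$ or of $\Gamma(h_n)$ to within $c$ then gives $\beta(R)$ to within $2c+2$. By Theorem \ref{core}, this would decide the halting problem.\end{proof}

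In view of Proposition \ref{conseq}, the question of ancilla size in \cite{BHLS} has no computable answer, even if one is content to come within one ebit of the entangling capacity.

\section{Outlook}

For gates and Hamiltonians we have excluded computable dimension bounds, but we have not produced an analogue of Corollary \ref{ten}, that is, a single example for which the supremum in (\ref{ent}) is not attained. Our reductions in section 5 are exact only in the limit $n\rightarrow\infty$. The gaps that we obtain are additive, and approximation within a constant factor remains to be decided for all three quantities.

It is natural to ask whether squashed entanglement is also uncomputable, which would strengthen \cite{AS}. Our method does not settle this. The invariant $\beta$ is built from the differences $S(XJ|E)-S(J|E)$, whereas squashed entanglement minimizes $S(A|E)+S(A|F)$ over ways of splitting a purifying system, so that only one sign occurs. A proof along the present lines would need some way of discounting what $E$ and $F$ learn about the label $j$.

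\end{document}
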